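\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\El}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Stability of the $k$-plane transform inequality]{Dimension-free stability and an inverse theorem for the $k$-plane transform inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the stability estimate
\begin{equation*}
1-\left(\frac{\|Tf\|_{n+1}}{A_{n,k}\|f\|_{p}}\right)^{n+1}\geq c\,\min\left\{1,\ \frac{(k+1)(n-k)}{n+1}\,d(f)^2\right\}
\end{equation*}
for the $k$-plane transform $T$ on $\R^n$. Here $1\leq k\leq n-1$, $p=\frac{n+1}{k+1}$, $f\geq0$, $A_{n,k}$ is the sharp constant, $d(f)$ is the Hellinger distance to the extremal functions, and $c>0$ is an \emph{absolute constant}. The exponent $2$ and the dependence on $n$ and $k$ are optimal. By means of a reversed Hardy-Littlewood-Sobolev inequality on each plane, we also describe, with polynomial bounds, the functions and sets for which $\|Tf\|_{n+1}$ is comparable to $\|f\|_p$. This answers questions of Drouot, which had been settled for the Radon transform and, as regards stability, for radial functions. As applications, we obtain the compactness of extremizing sequences and a dimension-free quantitative Busemann-Straus-Grinberg inequality for arbitrary Borel sets.
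\end{abstract}

\maketitle
{\small {\bf Keywords:} $k$-plane transform; Stability; Quasiextremals; Reversed Hardy-Littlewood-Sobolev inequality; Busemann intersection inequality.}

\section{Introduction}

Let $n\geq2$ and $1\leq k\leq n-1$. The $k$-plane transform of a function on $\R^n$ is $Tf(E)=\int_Ef$, where $E$ is an affine $k$-plane. Planes are measured by the invariant probability on their directions times Lebesgue measure on the orthogonal complement. The classical inequality of Oberlin and Stein \cite{OS}, Drury \cite{Dr} and Christ \cite{C1} reads
\begin{equation}\label{main}
\|Tf\|_{n+1}\leq A_{n,k}\|f\|_{p},\qquad p=\frac{n+1}{k+1},
\end{equation}
where $A_{n,k}$ denotes the best constant.

Its value was conjectured by Baernstein and Loss \cite{BL}, who treated $k=2$. It was found by Christ \cite{C4} for $k=n-1$ and by Drouot \cite{D1} for all $k$. By \cite{C4} and the work of Flock \cite{Fl}, the nonnegative functions giving equality are exactly the elements of
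$$\M:=\left\{c\left(1+|\phi(x)|^2\right)^{-\frac{k+1}{2}} \,\Big|\, c\geq0,\ \phi \text{ an invertible affine map}\right\}.$$

Much more is known for the Radon transform, $k=n-1$. Christ \cite{C2,C3,C4} described the quasiextremals, that is, the functions for which the two sides of \eqref{main} are comparable, and he proved that extremizing sequences are compact modulo symmetries. Drouot \cite{D2} then obtained a stability estimate in the sense of Bianchi and Egnell \cite{BE}. For $k<n-1$ his estimate is restricted to radial functions.

For general $k$, the compactness of extremizing sequences and the description of quasiextremals are Questions 3 and 4 in \cite{D1}. In \cite{D3}, Drouot calls the removal of the radial assumption ``an ambitious project'', and proposes as a first step to analyze the sets having large incidence with $k$-planes. To our knowledge, these problems have remained open, even for the X-ray transform in $\R^3$. We solve them here for all $n$ and $k$.

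\medskip

Our inverse theorem uses an analogue of the reversed Hardy-Littlewood-Sobolev inequality of Dou and Zhu \cite{DZ} and Beckner \cite{Be}, as developed for extended kernels by Dai, Hu and Liu \cite{DHL}. In \cite{DHL}, a kernel with a \emph{positive} power gives a lower bound for merely measurable data. A refined form of this bound prevents minimizing sequences from vanishing, and the problem is then moved to a sphere, where the extremal function is constant. We use a similar lower bound on each plane, with a positive power of a determinant as kernel. We insert in the kernel an additional factor which records the linear structure of the set (Lemma \ref{rev}). This leads to the following inverse theorem.

\begin{thm}\label{theorem1}
Let $0<\varepsilon\leq1$, and let $0\neq f\in L^p(\R^n)$ satisfy $\|Tf\|_{n+1}^{n+1}\geq\varepsilon\left(A_{n,k}\|f\|_p\right)^{n+1}$. Then there is $h\in\M$ with $\|h\|_p=1$ such that
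$$\int_{\R^n}|f|\,h^{p-1}dx\geq c_n\,\varepsilon^{4(n+2)^2}\|f\|_p.$$
If $f$ is the indicator function of a set $\Omega$, there is an ellipsoid $\El$ with
$$|\El|=|\Omega|,\qquad |\Omega\cap\El|\geq c_n\,\varepsilon^{6(n+2)^2}|\Omega|.$$
Here $c_n>0$ depends only on $n$.
\end{thm}

The powers of $\varepsilon$ are not claimed to be optimal. We turn next to functions for which \eqref{main} is nearly an equality. For $0\leq f\in L^p(\R^n)$, $f\neq0$, define
$$\D(f):=1-\left(\frac{\|Tf\|_{n+1}}{A_{n,k}\|f\|_p}\right)^{n+1},\qquad
d(f):=\inf_{h\in\M}\frac{\|f^{p/2}-h^{p/2}\|_2}{\|f^{p/2}\|_2}\leq1.$$

\begin{thm}\label{theorem2}
There is an absolute constant $c>0$ such that, for all $n\geq2$, all $1\leq k\leq n-1$ and all nonzero nonnegative $f\in L^p(\R^n)$,
\begin{equation}\label{stab}
\D(f)\geq c\,\min\left\{1,\ \frac{(k+1)(n-k)}{n+1}\,d(f)^2\right\}.
\end{equation}
Conversely, for every $n$ and $k$ there are functions with $d(f)>0$ arbitrarily small and $\D(f)\leq2\frac{(k+1)(n-k)}{n+1}d(f)^2$.
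\end{thm}

The uniformity in the dimension is new also for the Radon transform. Since the constant in Theorem \ref{theorem1} depends on $n$, we do not deduce \eqref{stab} from it. Instead we reach a neighborhood of $\M$ by continuous rearrangement. This device is due to Christ \cite{C5}. Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} combined it with a cutting of the perturbation at several heights to obtain the optimal dimensional dependence for the Sobolev inequality, and we follow their general plan. The main work is a local estimate which is uniform both as $p\to1$ and as $p\to\infty$.

Theorem \ref{theorem2} yields stability in $L^p$ and compactness.

\begin{thm}\label{theorem3}
There is an absolute constant $c>0$ such that
$$\D(f)\geq c\inf_{h\in\M}\|f-h\|_p^{\max\{2,p\}}\qquad\text{whenever } f\geq0,\ \|f\|_p=1.$$
If $f_m$ are real-valued and $\|Tf_m\|_{n+1}/\|f_m\|_p\to A_{n,k}$, then there are $c_m\in\R$ and invertible affine maps $\phi_m$ such that $c_mf_m\circ\phi_m\to(1+|x|^2)^{-\frac{k+1}{2}}$ in $L^p(\R^n)$.
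\end{thm}

Our last result is geometric. Let $2\leq j\leq N-1$, and let $dH$ be the invariant probability on the Grassmannian $G$ of $j$-dimensional linear subspaces of $\R^N$. For a Borel set $K\subset\R^N$ with $0<|K|<\infty$, let $K^*$ be the centered ball of the same volume. The inequality of Busemann and Straus \cite{BS} and Grinberg \cite{Gr} (see Gardner \cite{Ga} for Borel sets) states that
$$\Phi(K):=\int_G|K\cap H|^NdH\leq\Phi(K^*).$$
Put $\D(K):=1-\Phi(K)/\Phi(K^*)$. Let $\alpha(K)$ be the infimum of $|K\triangle\El|/|K|$ over centered ellipsoids with $|\El|=|K|$.

\begin{thm}\label{theorem4}
There is an absolute constant $c>0$ such that, for all such $N$, $j$ and $K$,
$$\D(K)\geq c\,\min\left\{1,\ \frac{j(N-j)}{N}\,\alpha(K)^2\right\}.$$
\end{thm}

For $j=N-1$, this is Busemann's intersection inequality \cite{Bu} with a remainder $c\,\alpha(K)^2$ that does not deteriorate with the dimension.

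\medskip

Section 2 contains the reversed inequality and the inverse theorem. The stability estimate is proved in Section 3. Sections 4 and 5 give the two applications.

\section{The proof of Theorem \ref{theorem1}}

We first move the problem to the sphere and fix notation for the whole paper. Put
$$N=n+1,\qquad j=k+1,\qquad p=\frac Nj,\qquad\theta=1-\frac1p=\frac{N-j}{N}.$$
Let $\sigma$ and $\sigma_H$ be the uniform probabilities on $\mathbb S^{N-1}$ and $\mathbb S^{N-1}\cap H$, and let $\kappa_m$ be the volume of the unit ball of $\R^m$. All functions and sets on the sphere are even. We write $\int u$ for $\int u\,d\sigma$, and $\E$ for expectation, in particular with respect to $dH$. Define
$$Ru(H):=\int u\,d\sigma_H,\qquad H\in G.$$

For $x\in\R^n$, let $\hat x=(1,x)$. We associate with $f$ the function $u(\pm\hat x/|\hat x|)=|\hat x|^jf(x)$. Integrals of $p$-homogeneous expressions are preserved up to a common constant factor, and $\|Tf\|_N$ is a constant multiple of $\|Ru\|_N$; see \cite[Section 3]{Fl}. Thus \eqref{main} becomes
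\begin{equation}\label{sph}
\|Ru\|_N\leq\|u\|_p,
\end{equation}
and $\D(f)=\D(u):=1-\|Ru\|_N^N/\|u\|_p^N$. For $L\in SL(N)$, set
$$\Pi_Lu(\omega):=|L\omega|^{-j}u\left(L\omega/|L\omega|\right).$$
Then $\M$ corresponds to $\{c\,\Pi_L1\}$. The map $\omega\mapsto L\omega/|L\omega|$ has Jacobian $|L\omega|^{-N}$. Hence $\Pi_L$ is an isometry of $L^p$ and, for $u\geq0$ and conjugate exponents $s,s'>1$,
\begin{equation}\label{change}
\int(\Pi_Lu)^{p/s}=\int u^{p/s}\,|L^{-1}\omega|^{-N/s'}.
\end{equation}

We pass between nonnegative functions and sets by means of
$$K_u:=\{t\omega\mid t\geq0,\ t^j\leq u(\omega)\},\qquad u_K(\omega):=\frac j2\int_\R\one_K(t\omega)|t|^{j-1}dt.$$
Polar coordinates give $u_{K_u}=u$, $|K_u|=\kappa_N\|u\|_p^p$ and $\Phi(K)=\kappa_j^N\|Ru_K\|_N^N$. We have $K_{\Pi_Lu}=L^{-1}K_u$, and $\Phi$ is $SL(N)$-invariant \cite{Gr,Ga}. So $\D(\Pi_Lu)=\D(u)$.

Let $K^\sharp:=K_{u_K}=\{y\leq1\}$, where $y(x):=|x|^N/u_K(x/|x|)^p$. On almost every line through the origin, $K$ and $K^\sharp$ have the same finite measure with respect to $|t|^{j-1}dt$. The measure $y^{-\theta}|t|^{N-1}dt$ is a multiple of this one. Therefore
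\begin{equation}\label{bath}
|K|-|K^\sharp|=\int_{K\triangle K^\sharp}|1-y^{-\theta}|\,dx\geq0,
\end{equation}
and consequently
\begin{equation}\label{DK}
1-\D(K)=\left(1-\D(u_K)\right)\left(|K^\sharp|/|K|\right)^j\leq1-\D(u_K).
\end{equation}

\medskip

For vectors $x_1,\dots,x_m$, let $[x]$ be the $m$-dimensional volume of the parallelepiped they span. For a Borel set $B$, define
$$\psi_B(x):=2^{-m}\int_{[-1,1]^m}\one_B(a_1x_1+\dots+a_mx_m)\,da\in[0,1].$$
Without the factor $\psi_B$, inequality \eqref{reversed} below is a non-sharp form of Busemann's random simplex inequality \cite{Bu}. For $m=2$ and star-shaped $B$, that inequality is the conformally invariant reversed Hardy-Littlewood-Sobolev inequality on the line.

\begin{lem}\label{rev}
(i) If $\lambda\geq1$ and $B\subset\R^m$ is a Borel set of finite measure, then
\begin{equation}\label{reversed}
\int_{B^m}[x]^\lambda\,\psi_B(x)\,dx\geq\left(2^m(m+1)\right)^{-\lambda}|B|^{m+\lambda}.
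\end{equation}
(ii) Let $\xi_0,\dots,\xi_m$ be independent random vectors in $\R^m$ with a common density bounded by $1$. The probability that every $m$ of them have determinant at most $t$ in absolute value does not exceed $2^m(m+1)t$.
\end{lem}

\begin{proof}
Let $P(x)=\{\sum_{i=1}^ma_ix_i\mid|a_i|\leq1\}$, so that $|P(x)|=2^m[x]$. Consider the absolute values of the $m+1$ maximal minors of a generic tuple $(x_0,\dots,x_m)$. If the one omitting $x_0$ is the largest, then $x_0\in P(x)$ by Cramer's rule.

By symmetry, the probability in (ii) is at most $m+1$ times the probability that $[\xi_1,\dots,\xi_m]\leq t$ and $\xi_0\in P(\xi_1,\dots,\xi_m)$. This proves (ii). The same symmetry gives
$$\frac{|B|^{m+1}}{m+1}\leq\int_{B^m}|B\cap P(x)|\,dx=2^m\int_{B^m}[x]\,\psi_B(x)\,dx.$$
Now (i) follows from Jensen's inequality and $\psi_B\geq\psi_B^\lambda$.
\end{proof}

In the rest of this section, $c$ and $C$ depend only on $N$, and $M:=2(N+1)^2$.

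\begin{lem}\label{inverse}
If $\Phi(K)\geq\varepsilon\Phi(K^*)$, there is a centered ellipsoid $\El\subset\R^N$ with
$$|\El|\leq C\varepsilon^{-M}|K|,\qquad|K\cap\El|\geq c\,\varepsilon^M|K|.$$
\end{lem}

\begin{proof}
By scaling, let $|K|=1$. The linear Blaschke-Petkantschin formula \cite[Theorem 7.2.1]{SW}, followed by \eqref{reversed} in each $H$ with $m=j$ and $\lambda=N-j$, gives
$$\eta:=\int_{K^j}\psi_K\,dx=b_{N,j}\int_G\int_{(K\cap H)^j}[x]^{N-j}\psi_{K\cap H}\,dx\,dH\geq c\,\Phi(K)\geq c\,\varepsilon.$$

Take independent $a_i$ uniform in $[-1,1]$ and $X_i$ uniform in $K$. Put $Y=\sum_{i=2}^ja_iX_i$ and $w(x)=\mathbb P(a_1x+Y\in K)$. Since $\int_Kw=\eta$, the set $K_1=\{x\in K\mid w(x)\geq\eta/2\}$ has measure at least $\eta/2$.

Let $\tau=\eta/4$. The event $\{|a_2|<\tau\}$ has probability $\tau$. The law of $Y$ restricted to the complementary event has a density $\varphi\leq\tau^{-N}$, so $\|\varphi\|_2^2\leq\tau^{-N}$. For $x\in K_1$, it follows that
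$$\int_{\R^N}\varphi\,F_x\,dy\geq\tau,\qquad\text{where}\quad F_x(y):=\frac12\int_{-1}^1\one_K(y+ax)\,da.$$
The measure $d\mu=|\widehat{\one_K}(\xi)|^2d\xi$ is a probability with density at most $1$. By the Cauchy-Schwarz inequality and Plancherel's theorem,
$$\beta:=\tau^{N+2}\leq\|F_x\|_2^2=\int_{\R^N}\left(\frac{\sin2\pi x\cdot\xi}{2\pi x\cdot\xi}\right)^2d\mu(\xi).$$
With $\rho=\beta^{-1/2}$, we conclude that $\mu\{\xi\mid|x\cdot\xi|\leq\rho\}\geq\beta/2$ for all $x\in K_1$.

Now choose $\xi_0,\dots,\xi_N$ independently with law $\mu$, and let $Q$ be the set of $x$ with $|x\cdot\xi_i|\leq\rho$ for all $i$. Then
$$\E|K\cap Q|\geq\frac\eta2\left(\frac\beta2\right)^{N+1}=:\gamma.$$
For $t=\gamma/(2^{N+1}(N+1))$, the event in Lemma \ref{rev}(ii) has probability at most $\gamma/2$. As $|K\cap Q|\leq1$, some outcome outside this event satisfies $|K\cap Q|\geq\gamma/2$. For that outcome, $Q$ lies in a centered parallelepiped of volume at most $(2\rho)^N/t$. Hence it lies in a centered ellipsoid of volume at most $C\rho^N/\gamma$. Since $1+(N+1)(N+2)+\frac12N(N+2)\leq M$, the lemma follows.
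\end{proof}

{\bf Proof of Theorem \ref{theorem1}.} Let $u$ correspond to $|f|$, normalized by $\|u\|_p=1$. Apply Lemma \ref{inverse} to $K_u$, and write $\El=L(B_\varrho)$ with $L\in SL(N)$ and $\varrho^N\leq C\varepsilon^{-M}$. Then
$$c\,\varepsilon^M\leq\kappa_N\int\min\{(\Pi_Lu)^p,\varrho^N\}\leq\kappa_N\varrho^{N-j}\int\Pi_Lu.$$
By \eqref{change} with $s=p$, we get $\int uh^{p-1}\geq c\,\varepsilon^{2M}$ for $h=\Pi_{L^{-1}}1$. This is the first assertion.

For the second, dilate so that $|\Omega|=1$. The set corresponding to $\one_\Omega$ is $K=\{t\hat x\mid x\in\Omega,\ |t|\leq1\}$. Let $\El$ be given by Lemma \ref{inverse}, and put $\El_t=\{x\in\R^n\mid t\hat x\in\El\}$. Then
$$|K\cap\El|=2\int_0^1|\Omega\cap\El_t|\,t^ndt,\qquad|\El|\geq2\int_0^1|\El_t|\,t^ndt.$$
By Markov's inequality, the values of $t$ with $|\El_t|>2|\El|/|K\cap\El|$ contribute at most half of the first integral. So some ellipsoid $\El_t$ satisfies $|\El_t|\leq C\varepsilon^{-2M}$ and $|\Omega\cap\El_t|\geq c\,\varepsilon^M$. It can be covered by $C\varepsilon^{-2M}$ homothetic ellipsoids of volume $1$, and one of them meets $\Omega$ in measure at least $c\,\varepsilon^{3M}$. \qed

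\section{The proof of Theorem \ref{theorem2}}

From now on, constants do not depend on $N$ or $j$. We begin with the spectrum of $R$ and two estimates for small sets. We then prove a local form of the theorem, and finally remove the locality by rearrangement.

Let $\mathcal H_{2l}$ be the space of spherical harmonics of degree $2l$. By the Funk-Hecke formula, $R^*R$ acts on $\mathcal H_{2l}$ as the number
$$\lambda_l=\E\,{}_2F_1\left(-l,l+\tfrac N2-1;\tfrac{N-1}2;1-t^2\right),$$
where $t$ is a coordinate of a uniform point of $\mathbb S^{j-1}$. Since $\E(1-t^2)^i=(\frac{j-1}2)_i/(\frac j2)_i$, Saalsch\"utz's formula gives the well-known values
\begin{equation*}
\lambda_l=\prod_{i=0}^{l-1}\frac{(2i+1)(2i+N-j)}{(2i+j)(2i+N-1)}.
\end{equation*}
The $i$-th factor is at most $\frac{2i+1}{2i+2}$, and also at most $(2i+1)^2\lambda_1$. Hence $\lambda_l$ decreases, $\lambda_l/\lambda_1\to0$ uniformly in $N$ and $j$, and
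\begin{equation}\label{spec}
\lambda_2\leq\tfrac34\lambda_1,\qquad\lambda_l\leq(l^2\lambda_1)^l.
\end{equation}
We also note that
\begin{equation}\label{par}
j\theta\geq\tfrac23,\qquad j^2\lambda_1=\tfrac N{N-1}\,j\theta,\qquad\tfrac1{N-1}\leq\sqrt{\lambda_1}\leq\tfrac32\theta.
\end{equation}
Let $P_l$ denote the orthogonal projection onto $\mathcal H_{2l}$ in $L^2(\sigma)$, and also the one onto $R\mathcal H_{2l}$ in $L^2(G)$. The next lemma adapts an argument given by Klartag and Regev \cite{KR} for hyperplanes.

\begin{lem}\label{small}
(i) Let $U\subset G$ have measure $m=e^{-\ell}$, where $1\leq\ell\leq\frac1{20}\lambda_1^{-1/2}$. Then $\|R^*\one_U-m\|_2\leq C\sqrt{\lambda_1}\,m\ell$.

(ii) Let $U\subset\mathbb S^{N-1}$ have measure $m>0$. Then $\|P_1\one_U\|_2\leq Cm\log\frac em$, and
$$\|R\one_U-m\|_2\leq\sqrt{\lambda_1}\,\min\left\{Cm^{1-\theta}\log\tfrac em,\ \chi(m)\sqrt m\right\},$$
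where $\chi$ is a universal function with $\chi(m)\to0$ as $m\to0$.
\end{lem}

\begin{proof}
In their standard metrics, both $\mathbb S^{N-1}$ and $G$ have Ricci curvature $N-2$. Their Laplacians are given by the same Casimir operator, so $-\Delta=2l(2l+N-2)$ on the range of $P_l$. The Bakry-\'Emery hypercontractivity theorem \cite[Chapter 5]{BGL} gives $\|e^{t\Delta}F\|_2\leq\|F\|_{1+a}$ for $a=e^{-2(N-2)t}$. Thus, on either space,
\begin{equation}\label{level}
\|P_l\one_U\|_2\leq a^{-l-\frac{2l^2}{N-2}}\,m^{\frac1{1+a}},\qquad0<a\leq1.
\end{equation}
Write $m=e^{-\ell}$. If $1\leq l\leq\ell\leq N-2$, take $a=l/\ell$ and use $(\ell/l)^l\leq e^{\ell/e}$. This gives
\begin{equation}\label{level2}
\|P_l\one_U\|_2\leq m\,(e^2\ell/l)^l.
\end{equation}

In the range of (i) we have $\ell\leq N-2$ by \eqref{par}. With $l_0=\lfloor\ell\rfloor+1\leq2\ell$, we obtain from \eqref{spec} that
\begin{align*}
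\sum_{l\geq1}\lambda_l\|P_l\one_U\|_2^2&\leq m^2\sum_{1\leq l<l_0}(e^4\ell^2\lambda_1)^l+\lambda_{l_0}m\\
&\leq Cm^2\ell^2\lambda_1+m^2(4e\ell^2\lambda_1)^{l_0}\leq Cm^2\ell^2\lambda_1.
\end{align*}
This proves (i), and the same bound for $R$ in the same range of $\ell$.

For $\ell\leq1$, we use $\|R\one_U-m\|_2\leq\sqrt{\lambda_1m}$. For $\ell\geq\frac1{20}\lambda_1^{-1/2}$, inequality \eqref{sph} gives $\|R\one_U-m\|_2\leq m^{1-\theta}\leq20\sqrt{\lambda_1}\,\ell\,m^{1-\theta}$. This proves the first bound in the minimum. The second follows from \eqref{level} with $a=\frac12$, which gives, for every $l\geq1$,
$$\|R\one_U-m\|_2^2\leq C_l\lambda_1m^{4/3}+\lambda_lm.$$

The bound for $P_1$ is trivial if $\ell\leq1$, and is \eqref{level2} if $1\leq\ell\leq N-2$. For larger $\ell$, it follows from $\|Y\|_\infty\leq N\|Y\|_2$ on $\mathcal H_2$.
\end{proof}

\begin{lem}\label{expand}
For each $\nu>0$ there are $\gamma,C>0$, depending only on $\nu$, such that
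$$\mathbb P\{H\mid j\sigma_H(U)\geq\nu\}\leq C\,(j\sigma(U))^{1+\gamma}\qquad\text{for all }U\subset\mathbb S^{N-1}.$$
\end{lem}

\begin{proof}
We may assume $j\sigma(U)\leq1$. Let $e,e'$ be independent and uniform on $\mathbb S^{j-1}$, and put $t=e\cdot e'$. There is $a=a(\nu)<1$ such that $\mathbb P(|t|>a)\leq\frac\nu{2j}$ for all $j\geq2$. Indeed, $\E t^4\leq3j^{-2}$ takes care of all but finitely many $j$.

Let $\Gamma$ be a standard Gaussian $N\times j$ matrix, $H$ its range, and $\tilde U$ the cone over $U$. Put $X=\mathbb P(\Gamma e\in\tilde U\mid\Gamma)$. By rotation invariance, $H$ is uniform and $\E[X\mid H]=\sigma_H(U)$. Given $e$ and $e'$, the vectors $\Gamma e$ and $\Gamma e'$ are standard Gaussian with correlation $t$. By Nelson's hypercontractivity theorem \cite{Ne}, both lie in $\tilde U$ with probability at most $\sigma(U)^{2/(1+|t|)}$. Hence, by Jensen's inequality,
\begin{align*}
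\E\left[\sigma_H(U)\left(\sigma_H(U)-\tfrac\nu{2j}\right)_+\right]&\leq\E\left[X\left(X-\tfrac\nu{2j}\right)_+\right]\\
&\leq\mathbb P\left(\Gamma e,\Gamma e'\in\tilde U,\ |t|\leq a\right)\leq j^{-2}(j\sigma(U))^{\frac2{1+a}}\,\E j^{2|t|}.
\end{align*}
Since $\E e^{\lambda t}\leq e^{\lambda^2/(2j)}$, we have $\E j^{2|t|}\leq C$. The lemma follows with $1+\gamma=\frac2{1+a}$.
\end{proof}

\medskip

We now introduce the quantity which measures closeness to $\M$. Let $s:=\min\{p,5\}$, so that $\theta\leq s-1\leq5\theta$. For $0\leq u\in L^p$, $u\neq0$, define
$$V(u):=j\left(\|u\|_p^p\,\Big(\sup_{L\in SL(N)}\int(\Pi_Lu)^{p/s}\Big)^{-s}-1\right)\geq0.$$
The functions $|L^{-1}\omega|^{-N/s'}$ in \eqref{change} have unit norm in $L^{s'}$. Hence $V$ is continuous in the $L^p$ norm, and $V(1)=0$. As $L\to\infty$, these functions tend to zero in measure, and so weakly. The supremum is therefore attained.

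After applying some $\Pi_L$ and multiplying by a constant, we may assume that the supremum equals $1$ and is attained at $L=I$. Differentiating \eqref{change} in $L$, we find
\begin{equation}\label{norm}
u^{p/s}=1+r,\qquad r\geq-1,\qquad\int r=0,\qquad P_1r=0.
\end{equation}
Write $b_q(t):=|1+t|^q-1-qt\geq0$, and define $\epsilon\geq0$ by
$$\int b_s(r)=\theta\epsilon^2,\qquad\text{so that}\quad V:=V(u)=j\theta\epsilon^2,\quad\|u\|_p^p=1+\frac Vj.$$
The elementary estimates for $b_q$ used below all come from
\begin{equation}\label{taylor}
b_q(t)=q(q-1)\int_0^t(t-y)(1+y)^{q-2}dy,\qquad t\geq-1.
\end{equation}
Moreover, \eqref{sph} applied to $1+\varphi$ gives
\begin{equation}\label{amp}
\E\,b_N(R\varphi)\leq\exp\Big(j\int b_p(\varphi)\Big)-1\qquad\text{if }\int\varphi=0.
\end{equation}

In the next three lemmas, we consider a \emph{sequence} of triples $(N,j,u)$ satisfying \eqref{norm}, with $0<V\to0$. Then $\epsilon\to0$ by \eqref{par}. Limits and the symbol $o(\cdot)$ refer to this sequence, and estimates are asserted far enough along it. We set $W:=(Ru)^N$.

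\begin{lem}\label{moderate}
For each fixed $\Lambda>1$, we have $\limsup V^{-1}\left(\E\min\{W,\Lambda\}-1\right)\leq\frac{15}{16}$.
\end{lem}

\begin{proof}
Fix $0<\delta<\frac12$. Put $r_1=r\one_{\{|r|\leq\delta\}}$ and $r_2=r-r_1$. For fixed $b\geq3$, split further $r_2=r_3+r_4$ with $r_4=r\one_{\{r>e^{b/\theta}\}}$. Let
$$Z=js\,Rr,\qquad Z_i=js\Big(Rr_i-\int r_i\Big),$$
so that $Z=Z_1+Z_2$ and $Z_2=Z_3+Z_4$. By \eqref{taylor},
\begin{equation}\label{sizes}
\frac{s(s-1)}2\|r_1\|_2^2\leq(1+C\delta)\theta\epsilon^2,\qquad\int|r_2|\log(2+|r_2|)\leq C_\delta\epsilon^2.
\end{equation}

\emph{Step 1. We have $\E\min\{Z_2^2,|Z_2|\}=o(V)$ and $\|P_1r_2\|_2=o(\epsilon)$.}

For $t>0$, let $m(t)$ be the measure of any one of the sets $\{\pm r_2>t\}$, $\{\pm r_3>t\}$. By \eqref{sizes}, $m(t)\leq C_\delta\epsilon^2$ and $\int_0^\infty m(t)\log(2+t)\,dt\leq C_\delta\epsilon^2$. We claim that, uniformly for $0\leq\vartheta\leq\frac13$,
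\begin{equation}\label{layer}
\int_0^{e^{b/\vartheta}}m(t)^{1-\vartheta}\log\frac e{m(t)}\,dt=o(\epsilon),
\end{equation}
where the upper limit is $\infty$ if $\vartheta=0$. Where $m(t)\geq\epsilon^2(2+t)^{-2}$, the integrand is at most $C_b\,\epsilon^{-2/3}\log(1/\epsilon)\,m(t)\log(2+t)$. Elsewhere it is at most $Cm(t)^{3/5}\leq C\epsilon^{6/5}(2+t)^{-6/5}$. This proves \eqref{layer}.

The layer cake formula, Lemma \ref{small}(ii) and \eqref{layer} with $\vartheta=0$ give $\|P_1r_2\|_2=o(\epsilon)$. In the same way, $\|Z_3\|_2=o(j\sqrt{\lambda_1}\,\epsilon)$. Here we use \eqref{layer} with $\vartheta=\theta$ if $\theta\leq\frac13$. If $\theta>\frac13$, then $|r_3|\leq e^{3b}$, and we use the bound involving $\chi$. By \eqref{par}, $\E Z_3^2=o(V)$.

Finally, $b_s(t)\geq t^s-st\geq(e^b-5)t$ for $t\geq e^{b/\theta}$. Hence $\E|Z_4|\leq Ce^{-b}V$. Since $\min\{Z_2^2,|Z_2|\}\leq4(Z_3^2+|Z_4|)$ and $b$ is arbitrary, Step 1 is complete.

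\emph{Step 2. Moments of $Z_1$.} We have $P_1r_1=-P_1r_2$ and $\frac{\theta s}{s-1}\leq\frac54$. So \eqref{spec}, \eqref{par} and \eqref{sizes} give
$$\frac{N-1}{2N}\,\E Z_1^2\leq\frac{s^2}2\,j\theta\left(\frac34\|r_1\|_2^2+o(\epsilon^2)\right)\leq\left(\frac{15}{16}+C\delta+o(1)\right)V.$$
Next apply \eqref{amp} to $\varphi=\pm(r_1-\int r_1)/(4\delta p)$. Since $|p\varphi|\leq\frac12$, we have $b_p(\varphi)\leq C\theta(p\varphi)^2$, and thus $j\int b_p(\varphi)\leq CV/\delta^2$. Also $NR\varphi=\pm Z_1/(4\delta s)$, and $b_N(z/N)\geq z^3/27$ for $z\geq0$. It follows that
$$\E|Z_1|^3\leq C\delta V.$$

\emph{Step 3.} By concavity, $u\leq1+\frac spr$. Hence $W\leq(1+Z/N)^N$, and
$$W-1-Z\leq\frac{N-1}{2N}Z^2e^{|Z|}.$$
Let $0<\eta<1$. We use this bound where $|Z_1|,|Z_2|\leq\eta$, and the bound $\Lambda+|Z|$ elsewhere. This gives
\begin{align*}
\min\{W,\Lambda\}-1-Z\leq{}&e^{2\eta}(1+\eta)\frac{N-1}{2N}Z_1^2\\
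&+C_{\Lambda,\eta}\left(|Z_1|^3+\min\{Z_2^2,|Z_2|\}\right).
\end{align*}
Take expectations and recall that $\E Z=0$. Divide by $V$ and pass to the limit along the sequence. Then let $\delta\to0$, and finally $\eta\to0$.
\end{proof}

It remains to show that large values of $W$ are negligible, in the sense that
\begin{equation}\label{tail}
\lim_{\Lambda\to\infty}\limsup V^{-1}\,\E[W;\,W>\Lambda]=0.
\end{equation}

\begin{lem}\label{tail1}
If $p$ is bounded along the sequence, then \eqref{tail} holds.
\end{lem}

\begin{proof}
In this proof, constants may depend on $\sup p$. Put $q=\max\{2,p\}\leq N-1$ and $\varphi=u-1$. Then $\int\varphi\leq0$ and $b_p(\varphi)\leq Cb_s(r)$. By \eqref{taylor}, $\int\min\{\varphi^2,|\varphi|\}\leq C\epsilon^2$, and so $\|\varphi\|_1\leq C\epsilon$.

Fix $a\geq4$, and define
$$\varphi_2=\varphi\one_{\{\varphi<-1/(4a)\}},\qquad\varphi_1=\varphi-\varphi_2,\qquad\psi_i=R\varphi_i-\int\varphi_i.$$
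Since $Ru\leq1+2\max\{\psi_1,\psi_2\}$, we have, with $z_0=\frac12\log\Lambda$,
\begin{equation}\label{two}
\E[W;\,W>\Lambda]\leq\sum_{i=1}^2\E\left[(1+2\psi_i)^N;\,N\psi_i>z_0\right].
\end{equation}
We take $\Lambda$ so large that $z_0\geq q+1$ along the whole sequence.

By \eqref{taylor}, $b_p(2at)\leq Ca^qb_p(t)$ for $t\geq-\frac1{4a}$. Convexity then gives
$$\int b_p\Big(a\varphi_1-a\int\varphi_1\Big)\leq\int b_p(2a\varphi_1)+b_p\Big(-2a\int\varphi_1\Big)\leq Ca^q\theta\epsilon^2.$$
So $\E\,b_N(a\psi_1)\leq Ca^qV$ by \eqref{amp}. The binomial theorem shows that
\begin{equation}\label{half}
b_N(y)\geq\tfrac12(1+y)^N\qquad\text{if }Ny\geq4.
\end{equation}
On the set $\{N\psi_1>z_0\}$, we have
$$\left(\frac{1+a\psi_1}{1+2\psi_1}\right)^N\geq\left(\frac{N+az_0}{N+2z_0}\right)^N\geq\left(\frac a3\right)^{q+1},$$
because the middle expression increases with $N$, and $N\geq q+1$. Hence the first term in \eqref{two} is at most $CV/a$.

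For the second term, $\|\varphi_2\|_2^2\leq\|\varphi_2\|_1\leq C_a\epsilon^2$. Since $\varphi_2\leq0$, it follows from \eqref{par} that
$$N\psi_2\leq C_aN\epsilon^2\leq C_aV\lambda_1^{-1/2}.$$
We claim that $\mathbb P(N\psi_2>z)\leq\exp(-zV^{-1/4})$ for all $z\geq1$. Suppose this fails for some $z$. Then $z\leq C_aV\lambda_1^{-1/2}$, so $\ell=zV^{-1/4}$ lies in the range of Lemma \ref{small}(i). Choose $U\subset\{N\psi_2>z\}$ of measure $m=e^{-\ell}$. Then
$$zm\leq N\int\varphi_2\,(R^*\one_U-m)\leq C_aN\epsilon\sqrt{\lambda_1}\,m\ell\leq C_aV^{1/4}zm,$$
which is impossible for small $V$. By the claim and $(1+2\psi_2)^N\leq e^{2N\psi_2}$, the second term in \eqref{two} is $o(V)$. Since $a$ is arbitrary, \eqref{tail} follows.
\end{proof}

\begin{lem}\label{tail2}
If $p\to\infty$ along the sequence, then \eqref{tail} holds.
\end{lem}

\begin{proof}
Now $s=5$ and $j\epsilon^2\leq2V$. We replace $u$ by $\max\{u,1-\frac1p\}$. This increases $W$, and it changes $u$ only on a set of measure $O(\epsilon^2)$. Put
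$$U=\{u^p>2\},\qquad\varphi=(u-1)\one_{U^c},\qquad v=(u-1)\one_U.$$
Then $|p\varphi|\leq1$, and $p\varphi=5r+O(r^2)$ on $U^c$. Since $\int r=0$, we obtain
\begin{equation}\label{basic}
\int u^p\leq1+C\epsilon^2,\qquad\int_Uu^p+\int(p\varphi)^2+\Big|\int p\varphi\Big|\leq C\epsilon^2.
\end{equation}
Define three functions on $G$ by
$$\mu=\frac{jR(u\one_U)}{Ru},\qquad X=NR\varphi,\qquad Y=jR(u^p\one_U).$$
Let $\gamma$ be given by Lemma \ref{expand} for $\nu=e^{-15}/4$. Choose $\tau\in(0,\frac12)$ with $(1-\tau)(1+\gamma)>1$, and put $\tau'=e^{-5}\tau/4$. These are absolute constants. Fix $a\geq2$. We cover $\{W>\Lambda\}$ by four regions.

\emph{Case (i). $\mu\geq1+\tau'$.} Let $\tilde u$ equal $V^{-1/p}u$ on $U$ and $u$ elsewhere. Then $\|\tilde u\|_p^p\leq1+C/j$ by \eqref{basic}. Jensen's inequality for the probability $u\,d\sigma_H/Ru$ gives $(R\tilde u)^N\geq WV^{-\mu}$. By \eqref{sph}, $\E[WV^{-\mu}]\leq C$. So this region contributes $O(V^{1+\tau'})$.

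\emph{Case (ii). $\mu<1+\tau'$ and $X>a$.} Let $y=R(2\varphi+v)$. Applying \eqref{sph} to $1+2\varphi+v$ and using \eqref{basic}, we get $\E\,b_N(y)\leq CV$. In the present region $Rv\leq\frac\mu jRu\leq\frac34Ru$, so that $Ru\leq4(1+\frac1p)\leq5$. Also $Ny\geq4$. By \eqref{half},
$$2b_N(y)\geq(Ru+R\varphi)^N\geq W\left(1+\frac a{5N}\right)^N\geq\frac{aW}5.$$
This region contributes at most $CV/a$.

\emph{Case (iii). $Y\geq aW$.} Since $\E Y\leq CV$, this region also contributes at most $CV/a$.

\emph{Case (iv). $\mu<1+\tau'$, $X\leq a$, $Y<aW$ and $w:=\log W>\log\Lambda$.} We claim that, if $\Lambda$ is large in terms of $a$, then
\begin{equation}\label{claim}
j\sigma_H\{u^p\geq e^{(1-\tau)w}\}\geq\nu.
\end{equation}
On $\mathbb S^{N-1}\cap H$, consider the function $t=p\log u$ and the measure $dm=j\,u\one_U\,d\sigma_H/Ru$, which has total mass $\mu$. Let $g_q(t)=q(1-e^{-t/q})$. For $t\geq0$, this is increasing in $q$ and $t$, and bounded by $\min\{q,t\}$. Since $Ru=e^{w/N}\geq1$,
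\begin{equation}\label{gp}
\int g_p(t)\,dm=\frac{NRv}{Ru}=g_N(w)-\frac X{Ru}\geq g_N(w)-a.
\end{equation}
In particular, $g_{2p}(w)\leq g_N(w)\leq\frac32p+a\leq\frac74p$. This forces $w\leq5p$.

Next, $\int e^{t(1-1/p)}dm\leq Y\leq ae^w$. For $t>(1+\tau)w$ and $p\geq4/\tau$, we have $t(1-\frac1p)-w\geq\frac{\tau t}4$. Hence $\int_{\{t>(1+\tau)w\}}t\,dm\leq4a/\tau$. Put $m_1=m\{|t-w|\leq\tau w\}$. As $g_p$ is $1$-Lipschitz, \eqref{gp} gives
$$g_p(w)-a\leq(1+\tau')\,g_p((1-\tau)w)+2\tau w\,m_1+\frac{4a}\tau.$$
Because $w\leq5p$, we have $g_p(w)-g_p((1-\tau)w)\geq e^{-5}\tau w=4\tau'w$. If $\tau'\log\Lambda\geq a+4a/\tau$, it follows that $m_1\geq\tau'/\tau=e^{-5}/4$. Finally, $u/Ru\leq e^{10}$ on $\{|t-w|\leq\tau w\}$. This proves \eqref{claim}.

By \eqref{basic}, $j\sigma\{u^p\geq e^z\}\leq CVe^{-z}$ for $z\geq1$. We split the region according to $i\leq w<i+1$, with integers $i\geq2$, and apply Lemma \ref{expand}. Its contribution is at most
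$$C\sum_{i\geq2}e^{i}\left(Ve^{-(1-\tau)i}\right)^{1+\gamma}\leq CV^{1+\gamma}.$$

Altogether, $\limsup V^{-1}\E[W;\,W>\Lambda]\leq C/a$ for all large $\Lambda$. Since $a$ is arbitrary, the lemma is proved.
\end{proof}

\begin{lem}\label{local}
There is an absolute constant $V_0\in(0,1]$ such that $\D(u)\geq V(u)/64$ whenever $V(u)\leq V_0$.
\end{lem}

\begin{proof}
Normalize $u$ as in \eqref{norm}. We claim that $\E W\leq1+\frac{31}{32}V$ if $V$ is below an absolute constant. This is clear for $V=0$. If the claim failed, there would be a sequence of counterexamples with $0<V\to0$, along which $p$ is either bounded or tends to infinity. Lemmas \ref{moderate}, \ref{tail1} and \ref{tail2} exclude this. Since $\|u\|_p^N\geq1+V$, we get $\D(u)\geq\frac V{32(1+V)}$.
\end{proof}

To pass to arbitrary functions, we use the continuous symmetrization of Brascamp, Lieb and Luttinger \cite{BLL}.

\begin{lem}\label{flow}
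Let $K$ be a finite union of convex polytopes with $|K|>0$, and let $\eta>0$. There is a family $(K_t)_{0\leq t\leq1}$, continuous in measure, such that $K_0=K$, $|K_t|=|K|$, $\Phi(K_t)\geq\Phi(K)$ and $|K_1\triangle K^*|<\eta$.
\end{lem}

\begin{proof}
Fix a unit vector $e$. For $z\in e^\perp$, let $K^z=\{y\in\R\mid z+ye\in K\}$. Almost every $H\in G$ is the graph of $z\mapsto\xi\cdot z$ over a $j$-dimensional subspace $H'\subset e^\perp$, with $\xi\in H'$. In these coordinates $dH=c_{N,j}(1+|\xi|^2)^{-N/2}d\xi\,dH'$, and the volume element of $H$ is $(1+|\xi|^2)^{1/2}dz$. Therefore
$$\Phi(K)=c_{N,j}\int dH'\int_{(H')^N}dz_1\cdots dz_N\int_{H'}\prod_{i=1}^N\one_{K^{z_i}}(\xi\cdot z_i)\,d\xi.$$

Each $K^z$ is a finite union of intervals. Let every interval keep its length while its center $c$ moves according to $\dot c=-c$, and merge intervals when they touch. Between collisions, the inner integral is a finite sum of volumes of polytopes $\{\xi\mid|\xi\cdot z_i-c_i|\leq l_i,\ 1\leq i\leq N\}$. By the Brunn-Minkowski inequality, each such volume is an even log-concave function of $(c_1,\dots,c_N)$. So it does not decrease during the motion.

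The motion preserves $|K|$ and is continuous in measure. It converges to the Steiner symmetral of $K$, which is again a finite union of convex polytopes. Finitely many Steiner symmetrizations bring $K$ within $\eta$ of $K^*$ in measure \cite{BLL}. It suffices to concatenate and reparametrize the corresponding motions.
\end{proof}

{\bf Proof of Theorem \ref{theorem2}.} We first show that
\begin{equation}\label{global}
\D(K)\geq\tfrac1{64}\min\{V_0,V(u_K)\}
\end{equation}
for every Borel set of finite positive measure. We have $|u_K-u_{K'}|\leq u_{K\triangle K'}$, so \eqref{bath} gives $\kappa_N\|u_K-u_{K'}\|_p^p\leq|K\triangle K'|$. Hence both sides of \eqref{global} are continuous in measure, and we may assume that $K$ is as in Lemma \ref{flow}.

If $V(u_K)\leq V_0$, then \eqref{global} follows from \eqref{DK} and Lemma \ref{local}. Otherwise take $\eta$ so small that $V(u_{K_1})<V_0$, and choose $t$ with $V(u_{K_t})=V_0$. Then
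$$\D(K)\geq\D(K_t)\geq\D(u_{K_t})\geq V_0/64.$$

Taking $K=K_u$ in \eqref{global}, we get $\D(u)\geq\frac1{64}\min\{V_0,V(u)\}$. By \eqref{taylor}, $b_s(r)\geq c\,\theta\left((1+r)^{s/2}-1\right)^2$. Under the normalization \eqref{norm} we have $\|u\|_p\geq1$, and hence
$$V(u)\geq c\,j\theta\,\|u^{p/2}-1\|_2^2\geq c\,j\theta\,d(u)^2.$$
Since $j\theta=\frac{(k+1)(n-k)}{n+1}$, this proves \eqref{stab}.

For the converse, fix $N$ and $j$. Take $u=1+tY$ with $Y\in\mathcal H_4$, $\|Y\|_2=1$ and $t\to0$. As $N(N-1)\lambda_1=jp(p-1)$, we have
$$\D(u)=\tfrac12jp(p-1)\left(1-\lambda_2/\lambda_1\right)t^2+o(t^2).$$
The nonzero functions $h^{p/2}$, $h\in\M$, are the powers $Q^{-N/4}$ of positive definite quadratic forms $Q$. If such functions tend to $1$ in $L^2$, then $Q\to1$ in measure, and hence uniformly. Their tangent space at $1$ is $\mathcal H_0\oplus\mathcal H_2$, which is orthogonal to $Y$. It follows that $d(u)^2=\frac14p^2t^2+o(t^2)$. Thus $\D(u)/d(u)^2\to2j\theta(1-\lambda_2/\lambda_1)<2j\theta$. \qed

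\section{The proof of Theorem \ref{theorem3}}

Since $j\theta\geq\frac23$ and $d(f)\leq1$, Theorem \ref{theorem2} gives $\D(f)\geq c\,d(f)^2$. Let $\|f\|_p=1$, and let $h\in\M$ satisfy $\|f^{p/2}-h^{p/2}\|_2\leq1$. If $p\geq2$, then $|f-h|^p\leq(f^{p/2}-h^{p/2})^2$. If $p<2$, the mean value theorem and H\"older's inequality give
$$\|f-h\|_p\leq\tfrac2p\,\|f^{p/2}-h^{p/2}\|_2\,\|f^{p/2}+h^{p/2}\|_2^{\frac2p-1}\leq6\,\|f^{p/2}-h^{p/2}\|_2.$$
The first assertion follows in both cases.

Now let $(f_m)$ be an extremizing sequence. Then $(|f_m|)$ is also extremizing. The quotient $\|Tf\|_{n+1}/\|f\|_p$ is affine invariant \cite{D1}. By the first assertion, after affine changes of variables and multiplication by constants, the corresponding functions on the sphere satisfy $|u_m|\to1$ in $L^p$.

Let $g_m\in\{-1,1\}$ be the sign of $u_m$. Then $\|u_m-g_m\|_p\to0$, so $\|Rg_m\|_N\to1$. Since $|Rg_m|\leq1$,
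$$\|Rg_m\|_N^N\leq\|Rg_m\|_2^2\leq\lambda_1+(1-\lambda_1)\Big(\int g_m\Big)^2.$$
As $\lambda_1<1$, we conclude that $|\int g_m|\to1$. Hence $\pm u_m\to1$ in $L^p$ for a suitable choice of signs. \qed

\section{The proof of Theorem \ref{theorem4}}

We may assume that $|K|=1$, and that $\D(K)$ is smaller than $\frac12$ and than the constant in \eqref{stab}. Put $u=u_K$. By \eqref{DK},
\begin{equation}\label{last}
\D(u)\leq\D(K),\qquad j\left(1-|K^\sharp|\right)\leq-\log(1-\D(K))\leq2\D(K).
\end{equation}

We first compare $K$ with $K^\sharp$. Let $0<t\leq1$, and let $y$ be as in \eqref{bath}. The set $\{|\log y|\leq t\}$ has measure $(e^t-e^{-t})|K^\sharp|\leq3t$. Outside this set, $|1-y^{-\theta}|\geq\theta t/2$. By \eqref{bath} and \eqref{last},
$$|K\triangle K^\sharp|\leq3t+\frac{4\D(K)}{j\theta\,t}.$$
Optimizing in $t$ gives $|K\triangle K^\sharp|^2\leq C\D(K)/(j\theta)$.

Next, Theorem \ref{theorem2} and \eqref{last} give $d(u)^2\leq C\D(K)/(j\theta)$. For nonzero $h\in\M$, the set $K_h$ is a centered ellipsoid, and
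$$|K^\sharp\triangle K_h|=\kappa_N\int|u^p-h^p|\leq\kappa_N\|u^{p/2}-h^{p/2}\|_2\,\|u^{p/2}+h^{p/2}\|_2.$$
Hence $\inf_h|K^\sharp\triangle K_h|\leq3\,d(u)$. Dilating $K_h$ to volume $1$ changes it by a set of measure $\big||K_h|-1\big|\leq|K\triangle K_h|$. Therefore
$$\alpha(K)\leq2|K\triangle K^\sharp|+6\,d(u)\leq C\left(\frac{\D(K)}{j\theta}\right)^{1/2}.$$
Since $j\theta=j(N-j)/N$, the theorem is proved. \qed

\begin{thebibliography}{99}

\bibitem{BL} A. Baernstein II and M. Loss, \emph{Some conjectures about $L^p$ norms of $k$-plane transforms}, Rend. Sem. Mat. Fis. Milano 67 (1997), 9--26.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{Be} W. Beckner, \emph{Functionals for multilinear fractional embedding}, arXiv:1405.5453.

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

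\bibitem{BLL} H. J. Brascamp, E. H. Lieb and J. M. Luttinger, \emph{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. 17 (1974), 227--237.

\bibitem{Bu} H. Busemann, \emph{Volume in terms of concurrent cross-sections}, Pacific J. Math. 3 (1953), 1--12.

\bibitem{BS} H. Busemann and E. G. Straus, \emph{Area and normality}, Pacific J. Math. 10 (1960), 35--72.

\bibitem{C1} M. Christ, \emph{Estimates for the $k$-plane transform}, Indiana Univ. Math. J. 33 (1984), 891--910.

\bibitem{C2} M. Christ, \emph{Quasiextremals for a Radon-like transform}, preprint.

\bibitem{C3} M. Christ, \emph{On extremals for a Radon-like transform}, arXiv:1106.0728.

\bibitem{C4} M. Christ, \emph{Extremizers of a Radon transform inequality}, arXiv:1106.0719.

\bibitem{C5} M. Christ, \emph{A sharpened Riesz-Sobolev inequality}, arXiv:1706.02007.

\bibitem{DHL} W. Dai, Y. Hu and Z. Liu, \emph{Sharp reversed Hardy-Littlewood-Sobolev inequality with extended kernel}, arXiv:2006.03760.

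\bibitem{DEFFL} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank and M. Loss, \emph{Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence}, arXiv:2209.08651.

\bibitem{DZ} J. Dou and M. Zhu, \emph{Reversed Hardy-Littlewood-Sobolev inequality}, arXiv:1309.1974.

\bibitem{D1} A. Drouot, \emph{Sharp constant for a $k$-plane transform inequality}, Anal. PDE 7 (2014), 1237--1252; arXiv:1111.5061.

\bibitem{D2} A. Drouot, \emph{Quantitative form of certain $k$-plane transform inequalities}, arXiv:1205.3251.

\bibitem{D3} A. Drouot, \emph{Existence and non-existence of extremizers for certain $k$-plane transform inequalities}, arXiv:1412.4876.

\bibitem{Dr} S. W. Drury, \emph{Generalizations of Riesz potentials and $L^p$ estimates for certain $k$-plane transforms}, Illinois J. Math. 28 (1984), 495--512.

\bibitem{Fl} T. C. Flock, \emph{Uniqueness of extremizers for an endpoint inequality of the $k$-plane transform}, arXiv:1307.6551.

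\bibitem{Ga} R. J. Gardner, \emph{The dual Brunn-Minkowski theory for bounded Borel sets: dual affine quermassintegrals and inequalities}, Adv. Math. 216 (2007), 358--386.

\bibitem{Gr} E. L. Grinberg, \emph{Isoperimetric inequalities and identities for $k$-dimensional cross-sections of convex bodies}, Math. Ann. 291 (1991), 75--86.

\bibitem{KR} B. Klartag and O. Regev, \emph{Quantum one-way communication can be exponentially stronger than classical communication}, Proc. 43rd ACM Symposium on Theory of Computing (2011), 31--40.

\bibitem{Ne} E. Nelson, \emph{The free Markoff field}, J. Funct. Anal. 12 (1973), 211--227.

\bibitem{OS} D. M. Oberlin and E. M. Stein, \emph{Mapping properties of the Radon transform}, Indiana Univ. Math. J. 31 (1982), 641--650.

\bibitem{SW} R. Schneider and W. Weil, \emph{Stochastic and Integral Geometry}, Springer, 2008.

\end{thebibliography}

\end{document}
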